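\documentclass{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{remark}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\fS}{{\mathfrak S}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbS}{\mathbb{S}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\too}{\longrightarrow}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Ind}{Ind}
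\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\colim}{colim}
\DeclareMathOperator{\id}{id}

\begin{document}

\title{Brauer groups, fibre functors, and (equivariant) ring spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It is an open question whether every invertible presentable stable $\infty$-category over a commutative ring spectrum comes from an Azumaya algebra. We give a criterion for a positive answer, which applies over any rigidly-compactly generated base and involves only its residue fields. No connectivity, finiteness, or bound on the chromatic height is required. After inverting $2$, this settles the question for the derived global sections of quasi-compact quasi-separated schemes, for nonconnective square-zero extensions, for cochain algebras of finite complexes, for ring spectra of bounded height, and for genuine equivariant spectra. The main tool also yields a nilpotence theorem with the optimal exponent two. The question for arbitrary ring spectra remains open.
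\end{abstract}

\maketitle

\section{Introduction and statement of results}
Let $(\cT,\otimes,\one)$ be a presentably symmetric monoidal stable $\infty$-category which is {\em rigidly-compactly generated}: it is compactly generated, and its subcategory $\cT^c$ of compact objects consists of the dualizable objects. By a {\em $\cT$-module} we mean a module over $\cT$ in presentable $\infty$-categories. An algebra in $\cT$ is {\em Azumaya} if its category of modules is a $\otimes$-invertible $\cT$-module. Let us say that $\cT$ has the {\em Azumaya property} if every $\otimes$-invertible $\cT$-module is of this form. Equivalently, the Picard group of the category of $\cT$-modules is the Brauer group of $\cT$.

Does $\Mod(R)$ have the Azumaya property for every commutative ring spectrum $R$? This question goes back to To\"en \cite{Toen}; see also the introductions of \cite{Ramzi,Stefanich}. The compactly generated invertible modules were treated by To\"en and by Antieau--Gepner \cite{AG}. The difficulty is that an invertible module has, a priori, no nonzero compact object. Stefanich \cite{Stefanich} proved the Azumaya property when $R$ is connective and truncated, the Noetherian case being due independently to Antieau and Ramzi.

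In this article connectivity is replaced by a condition on residue fields. A {\em fibre functor} on $\cT$ is a symmetric monoidal homological functor $H$ from the homotopy category of $\cT^c$ to the category of finite dimensional super vector spaces over a field $k$. Its {\em characteristic} is that of $k$. The objects killed by $H$ form a prime ideal in the sense of Balmer \cite{Balmer}. Given a prime $\cP\subset\cT^c$, we write $\cT_\cP$ for the finite localization of $\cT$ which kills $\cP$. Here is the main result.

\begin{theorem}\label{thm:main1}
Suppose that every prime $\cP\subset\cT^c$ satisfies one of the following conditions:
\begin{itemize}
\item[(A1)] $\cP$ is the kernel of a fibre functor of characteristic $p>2$;
\item[(A2)] there is a nonzero dualizable commutative algebra in $\cT_\cP$ whose category of modules is $\otimes$-equivalent to $\Mod(R)$, with $R$ a rational commutative ring spectrum.
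\end{itemize}
Then $\cT$ has the Azumaya property. In particular, all the $\otimes$-invertible $\cT$-modules are compactly generated.
\end{theorem}

At the level of a residue field, an invertible module always has objects of finite length. The obstructions to lifting them lie in cohomological degree $\geq2$, and we show that all such classes vanish after tensoring with a suitable compact object. The same mechanism gives our second result. Nilpotence theorems, as in \cite{BalmerNil,HS}, assert that an unspecified tensor power of a morphism vanishes. Here the exponent is two.

\begin{theorem}\label{thm:main2}
Let $H$ be a fibre functor of characteristic $p>2$ which kills no nonzero object of $\cT^c$. If $f$ and $g$ are morphisms of $\cT^c$ with $H(f)=0$ and $H(g)=0$, then there is a nonzero object $z\in\cT^c$ such that $f\otimes g\otimes\id_z=0$.
\end{theorem}

\begin{remark}
\begin{itemize}
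\item[(i)] Theorem \ref{thm:main1} falls short of a complete answer to the above question. It excludes residue characteristic $2$, as well as the primes of positive characteristic which have no fibre functor. The stable module category of the cyclic group $C_p$, $p>2$, has such a prime: a fibre functor would send the $2$-dimensional indecomposable module to $k^{2|0}$, although its $(p-1)^{\mathrm{st}}$ symmetric power is stably zero.
\item[(ii)] The proof is local. For any $\cT$, it produces a nonzero compact object in every invertible $\cT_\cP$-module as soon as $\cP$ satisfies (A1) or (A2).
\end{itemize}
\end{remark}

\section{Applications}
A prime $\cP\subset\cT^c$ has {\em characteristic $p>0$} if $\cone(p\colon\one\to\one)\notin\cP$. If there is no such prime number, then $\cP$ has {\em characteristic zero} and $\cT_\cP$ is $\bbQ$-linear. A commutative ring spectrum $R$ has {\em enough fibre functors} if every prime of $\Mod(R)^c$ of positive characteristic is the kernel of a fibre functor.

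\subsection{Nonconnective ring spectra}
\begin{theorem}\label{thm:rings}
Let $R$ be a commutative ring spectrum in which $2$ is invertible. If $R$ has enough fibre functors, then $\Mod(R)$ has the Azumaya property. The ring spectrum $R$ has enough fibre functors in each of the following cases:
\begin{itemize}
\item[(i)] $R=R\Gamma(X,\cO_X)$, with $X$ a quasi-compact quasi-separated scheme;
\item[(ii)] there is a map $R\to R'$ such that $R'$ has enough fibre functors and $R'\otimes_R-$ is conservative;
\item[(iii)] $R=\bbS[1/2]$;
\item[(iv)] $R$ has bounded height: for every prime $p$ there is a nonzero finite $p$-local spectrum $F$ with $F\otimes R=0$.
\end{itemize}
\end{theorem}

\begin{example}[Square-zero extensions and cochains]
Let $R'$ be an ordinary commutative $\bbZ[1/2]$-algebra, or any other ring spectrum covered by Theorem \ref{thm:rings}. Item (ii) applies to every square-zero extension $R\to R'$ by an $R'$-module $M$, because $R$ is an extension of two $R'$-modules. The homotopy groups of $M$ may be unbounded in both directions. It also applies to the cochain algebra $(R')^X$ of a finite connected complex $X$, which the skeleta of $X$ filter by $R'$-modules.
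\end{example}

\subsection{Equivariant spectra}
Let $G$ be a finite group, $\mathrm{Sp}^G$ the category of genuine $G$-spectra, and $\Phi^K$ the geometric fixed point functor of a subgroup $K\subset G$.

\begin{theorem}\label{thm:equivariant}
Let $R$ be a commutative algebra in $\mathrm{Sp}^G$ in which $2$ is invertible. If all the ring spectra $\Phi^KR$ have enough fibre functors, then $\Mod_R(\mathrm{Sp}^G)$ has the Azumaya property.
\end{theorem}

\begin{example}
The category $\mathrm{Sp}^G[1/2]$ has the Azumaya property, by Theorem \ref{thm:rings}(iii). So does the category of modules over any commutative $KU_G[1/2]$-algebra, because its geometric fixed points are $KU$-algebras and hence have bounded height.
\end{example}

\subsection{Nilpotence}
\begin{example}[Finite spectra]
Let $f$ and $g$ be maps of finite $p$-local spectra, $p>2$, which vanish in mod $p$ homology. By Theorem \ref{thm:main2}, the map $f\wedge g\wedge Z$ is null for some nonzero finite $p$-local spectrum $Z$.
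\end{example}

\begin{example}[Optimality]
One morphism does not suffice in Theorem \ref{thm:main2}. Let $\cT^c$ be the bounded derived category of finite dimensional representations of $\mathbb G_a$ over $\overline{\bbF}_p$, let $H$ be total cohomology, and let $f\colon\one\to\Sigma\one$ classify the standard $2$-dimensional representation. If $f\otimes\id_z=0$, then each cohomology group of $z$ has a linear endomorphism $N$ whose conjugate by $t\in\overline{\bbF}_p$ is $N+t$. Since $N$ has finitely many eigenvalues, this forces $z=0$.
\end{example}

\section{Compact morphisms}\label{sec:compact}
We collect here the facts about dualizable categories which will be needed; general references are \cite[\S1]{Efimov} and \cite{Ramzi}. Equalities of morphisms are understood in the homotopy category, and $f\otimes z$ stands for $f\otimes\id_z$.

Let $\cC$ be an invertible $\cT$-module. Since $\cT$ is rigid, $\cC$ is a dualizable stable category. Thus, for a suitable uncountable regular cardinal $\kappa$, the colimit functor $\cI:=\Ind(\cC^\kappa)\to\cC$ has a fully faithful $\cT$-linear left adjoint $\hat\jmath$. We regard $\cI$ as a subcategory of $\Ind(\cC)$, and write $\jmath\colon\cC\to\Ind(\cC)$ for the Yoneda embedding. A morphism $f\colon x\to x'$ is {\em compact} if $\jmath(f)$ lifts to $\hat\jmath(x')$. The following facts are standard.
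\begin{itemize}
\item The composite of a compact morphism with a map to a filtered colimit factors through one of the terms.
\item Every compact morphism is a composite of two compact morphisms.
\item Every $x\in\cC$ is a filtered colimit of objects $a_i\in\cC^\kappa$ with all $a_i\to x$ compact.
\item Extension of scalars preserves compact morphisms.
\end{itemize}

\subsection{Compact objects}
Let $q\colon\cC\to\Ind(\cC)$ be the exact functor $\cone(\hat\jmath\to\jmath)$. An object $x$ is compact if and only if $q(x)=0$. As $\colim q(x')=0$, there are no nonzero maps from the image of $\hat\jmath$ to $q(x')$. Hence maps $q(x)\to q(x')$ are the same as maps $\jmath(x)\to q(x')$, and $f$ is compact if and only if $q(f)=0$. This proves the following Fredholm criterion, which is a form of an observation of Clausen--Scholze \cite{CS}.

\begin{lemma}\label{lem:fredholm}
Let $\iota,j\colon x'\to x$ be morphisms of $\cC$. If $\cone(\iota)$ is a compact object and $j$ is a compact morphism, then $\cone(\iota-j)$ is a compact object.\qed
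\end{lemma}

For a commutative algebra $A$ in $\cT$, put $\cC_A:=\Mod_A(\cC)$. This is an invertible $\Mod_A(\cT)$-module.

\begin{lemma}\label{lem:descent}
\begin{itemize}
\item[(i)] If $A$ is dualizable, the forgetful functor $\cC_A\to\cC$ preserves compact objects.
\item[(ii)] If $A=\colim A_i$ is a filtered colimit of commutative algebras, every compact object of $\cC_A$ is a retract of the image of a compact object of some $\cC_{A_i}$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) The right adjoint $A^\vee\otimes-$ preserves colimits.

(ii) A compact object $c=\colim_i A\otimes_{A_i}c$ is a retract of one of the terms. After replacing $\cT$ by $\Mod_{A_i}(\cT)$, there is therefore a split epimorphism $r\colon A\otimes x\to c$ with $x\in\cC$. Its section lifts to $s\colon c\to A\otimes a$ for some compact morphism $f\colon a\to x$. Then $e:=sr(A\otimes f)$ is an idempotent with image $c$. Factor $f$ into compact morphisms $a\to a'\to x$. The map $a'\to A\otimes a$ induced by $sr$ lifts to some $A_l\otimes a$. Hence $e$ comes from a compact endomorphism $e_l$ of $A_l\otimes a$ in $\cC_{A_l}$. The object $\cone(1-e_l)$ is compact by Lemma \ref{lem:fredholm}, and its image in $\cC_A$ is $c\oplus\Sigma c$.
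\end{proof}

\subsection{Consequences of invertibility}
Let $\cD$ be the category of colimit-preserving $\cT$-linear functors $\cC\to\cT$. Evaluation is an equivalence $\cD\otimes_\cT\cC\simeq\cT$. The category of colimit-preserving $\cT$-linear endofunctors of $\cC$ is equivalent both to $\cT$ and, via $(y,x)\mapsto y(-)\otimes x$, to $\cD\otimes_\cT\cC$. The two resulting equivalences $\cD\otimes_\cT\cC\simeq\cT$ differ by an invertible object $\ell\in\cT$. In other words, we have equivalences
\begin{equation}\label{eq:swap}
y(x')\otimes x\simeq\ell\otimes y(x)\otimes x'
\end{equation}
which are natural in $y\in\cD$ and $x,x'\in\cC$.

\begin{lemma}\label{lem:proper}
If $x\to x'$ in $\cC$ and $y\to y'$ in $\cD$ are compact morphisms, then $y(x)\to y'(x')$ factors through a compact object of $\cT$.
\end{lemma}
\begin{proof}
Enlarge $\kappa$ so that $x$ and $y$ are $\kappa$-compact. The two morphisms give a map from the compact object $\jmath(y)\otimes\jmath(x)$ of $\Ind(\cD^\kappa)\otimes_\cT\cI$ to the image of $y'(x')$ under the colimit-preserving functor $\hat\jmath\otimes\hat\jmath$. This map factors through the image of a compact object of $\cT$. Now apply $\colim\otimes\colim$.
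\end{proof}

For $a\in\cC^\kappa$, the $\cT$-valued mapping object $a^\vee:=\hom_\cI(\jmath(a),\hat\jmath(-))$ belongs to $\cD$. It comes with a natural evaluation $a^\vee(x)\otimes a\to x$. The compact morphisms $a\to x$ are those induced by maps $\one\to a^\vee(x)$. More generally, for $z\in\cT^c$, every map $z\to a^\vee(x)\otimes z$ induces a compact morphism $z\otimes a\to z\otimes x$. If $c$ is a compact object, then $c^\vee=\hom(c,-)$ is compact in $\cD$ by the Yoneda lemma. In this case Lemma \ref{lem:proper} shows that the endomorphism algebra $c^\vee(c)$ lies in $\cT^c$.

\section{Proof of Theorem \ref{thm:main1}}
A fibre functor $H$ extends to a coproduct-preserving symmetric monoidal homological functor on $\cT$; see \cite[\S2]{BKS}. A {\em cover} is a morphism $\pi\colon E\to\one$ of $\cT^c$ such that $H(\pi)$ is surjective. We always write $\varphi\colon V\to E$ for its fibre. A cover {\em refines} $\pi$ if it factors through $\pi$. Any two covers are refined by their tensor product.

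\begin{definition}\label{def:AR}
The fibre functor $H$ has the {\em Artin--Rees property} if for every cover $\pi$ there is a morphism $\mu\colon z_0\to E\otimes E\otimes z$ of $\cT^c$, with $H(z)\neq0$, such that:
\begin{itemize}
\item[(i)] the composite $\varpi:=(\pi\otimes\pi\otimes z)\mu\colon z_0\to z$ is surjective on $H$;
\item[(ii)] the restriction of $\mu$ to the fibre $z_1$ of $\varpi$ factors through $(V\otimes E\oplus E\otimes V)\otimes z$.
\end{itemize}
\end{definition}

If such a morphism exists for a refinement of $\pi$, then one exists for $\pi$. We establish the Artin--Rees property in \S\S\ref{sub:odd}--\ref{sub:zero}, use it to construct a compact object in \S\ref{sub:object}, and globalize in \S\ref{sub:global}.

\subsection{Odd characteristic}\label{sub:odd}
\begin{proposition}\label{prop:odd}
A fibre functor of characteristic $p>2$ which kills no nonzero object of $\cT^c$ has the Artin--Rees property.
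\end{proposition}

The idea, familiar from Peskine--Szpiro \cite{PS}, is to replace $V\to E$ by its Frobenius twist. We describe this twist through the cyclic action on tensor powers, as in \cite{Ostrik}. It will be realized in $\cT$ after tensoring with a summand of a tensor power, of the kind used in J.~Smith's construction of finite complexes \cite[App.~C]{Ravenel}.

Under the hypothesis of the proposition, $H$ detects isomorphisms in $\cT^c$. In particular, $\cT$ is $\bbZ_{(p)}$-linear. Fix a $p$-cycle $\sigma$ in the symmetric group $\fS_p$.

\begin{lemma}\label{lem:core}
For every $W\in\cT^c$ there are a nonzero object $z_W\in\cT^c$ and endomorphisms $b_W,\gamma_W$ of $W^{\otimes p}\otimes z_W$ such that:
\begin{itemize}
\item[(i)] $b_W$ is an $\fS_p$-equivariant idempotent, and $1-b_W=\sum_{i=0}^{p-1}\sigma^i\gamma_W\sigma^{-i}$;
\item[(ii)] the alternating group acts trivially on the image of $H(b_W)$.
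\end{itemize}
\end{lemma}
\begin{proof}
Write $H(W)=k^{m|n}$. Let $\rho$ be the Young diagram which is the union of $m$ rows, of lengths $n+(p-1)(m+1-i)$ for $1\leq i\leq m$, and $n$ columns, of lengths $m+(p-1)(n+1-j)$ for $1\leq j\leq n$. The box $(i,j)$ of the $m\times n$ rectangle has hook length $p(m+1-i)+p(n+1-j)-1$. A box to the right of the rectangle with leg length $l$ has hook length $pl+r$ with $1\leq r\leq p-1$, and the boxes below the rectangle behave symmetrically. Hence $\rho$ is a $p$-core.

Let $d:=|\rho|$. Recall that the $p$-blocks of symmetric groups are labelled by $p$-cores \cite[Ch.~6]{JK}. Let $\varepsilon\in\bbZ_{(p)}[\fS_d]$ and $b\in\bbZ_{(p)}[\fS_{p+d}]$ be the block idempotents with core $\rho$. Define $z_W:=\varepsilon W^{\otimes d}$, and let $b_W$ be the action of $b$.

The centralizer of $\sigma$ in $\fS_{p+d}$ is $\langle\sigma\rangle\times\fS_d$, and the Brauer homomorphism
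\[
\bbZ_{(p)}[\fS_{p+d}]^{\langle\sigma\rangle}\too\bbF_p[\langle\sigma\rangle\times\fS_d]
\]
sends $b$ to $1\otimes\varepsilon$; see \cite{Puig}. Its kernel is spanned by the sums over free orbits and by $p$ times the centralizing elements. So it consists of the elements $\sum_i\sigma^i\gamma\sigma^{-i}$. Write $(1-b)\varepsilon$ in this form, and let $\gamma_W$ be the action of $\varepsilon\gamma\varepsilon$. This proves (i).

By Berele--Regev \cite{BR}, the irreducible representation labelled by $\lambda$ occurs in $(\bbQ^{m|n})^{\otimes|\lambda|}$ if and only if $\lambda$ does not contain the box $(m+1,n+1)$. Thus $\varepsilon$ cuts out a nonzero summand of the lattice $(\bbZ_{(p)}^{m|n})^{\otimes d}$, and $H(z_W)\neq0$.

Similarly, the image of $H(b_W)$ is obtained by extension of scalars from the lattice $b\varepsilon(\bbZ_{(p)}^{m|n})^{\otimes(p+d)}$. Rationally, this $\fS_p$-module is a sum of skew representations of shape $\lambda/\rho$, where $\lambda/\rho$ is a rim hook with $p$ boxes which avoids $(m+1,n+1)$. Such a rim hook lies either to the right of the rectangle or below it. In the first case it cannot meet two consecutive rows, because the lower one would already contribute $p$ boxes. So it is a single row. In the second case it is a single column. Hence only the trivial and the sign representations occur, which proves (ii).
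\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:odd}]
The fibre of $p\colon\one\to\one$ is a cover. After refining $\pi$, we may therefore assume that $p\pi=0$. Put $z:=z_V\otimes z_E$. Let $M_V\subset V^{\otimes p}\otimes z$ and $M_E\subset E^{\otimes p}\otimes z$ be the summands cut out by $b_V$ and $b_E$. Consider the $\fS_p$-equivariant maps
\[
\Phi:=(\varphi^{\otimes p}\otimes z)|_{M_V},\qquad\psi:=b_E\Phi\colon M_V\too M_E.
\]

For a super vector space $U$, the Tate cohomology $\hat H^0(\langle\sigma\rangle,U^{\otimes p})$ is the Frobenius twist of $U$, which is exact in $U$. By Lemma \ref{lem:core}, the Tate cohomology of $H(W^{\otimes p}\otimes z)$ is $H(M_W)$, for $W=V,E$. Consequently, $\psi$ and $\pi^{\otimes p}\otimes z$ induce an exact sequence
\begin{equation}\label{eq:frobenius}
0\too H(M_V)\too H(M_E)\too H(z)\too0.
\end{equation}
The group $\fS_p$ acts trivially on the last term. The composite $M_V\to M_E\to z$ need not vanish in $\cT$, and we now correct it.

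{\em Step 1.} Let $t:=\sum_i(\sigma^{-i}-1)$, acting on $M_V$. We claim that
\begin{equation}\label{eq:t}
t=t'\psi\quad\text{for some }t'\colon M_E\to M_V\text{ with }H(t')=0.
\end{equation}
Given a transposition $\tau$, decompose $\psi=\psi^+\oplus\psi^-$ according to the eigenvalues $\pm1$ of $\tau$. By \eqref{eq:frobenius}, the map $\psi^-$ is invertible. Hence $\tau-1=u_\tau\psi$ on $M_V$, where $u_\tau$ vanishes on the $(+1)$-eigenobject of $M_E$. The elements $\tau-1$ generate the augmentation ideal of $\bbZ[\fS_p]$ as a left ideal. So $t=t'\psi$, where $t'$ is a left $\bbZ[\fS_p]$-linear combination of the $u_\tau$.

By Lemma \ref{lem:core}(ii), all transpositions act in the same way on $H(M_E)$. Thus $H(t')$ kills their common $(+1)$-eigenspace. The $(-1)$-eigenspace lies in the image of $H(\psi)$, and $H(t')H(\psi)=H(t)=0$ because $\sigma$ is an even permutation. This proves \eqref{eq:t}.

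{\em Step 2.} Let $\theta$ be the map from $E\otimes E\otimes z$ to the cone of $(V\otimes E\oplus E\otimes V)\otimes z\to E\otimes E\otimes z$. Let
\[
\nu:=E\otimes E\otimes\pi^{\otimes(p-2)}\otimes z\colon E^{\otimes p}\otimes z\too E\otimes E\otimes z.
\]
The maps $\pi\otimes E-E\otimes\pi$ and $p\cdot\id_E$ are killed by $\pi$, so they factor through $V$. The first factorization shows that $\theta\nu$ is invariant under $(1\,3)$ and $(2\,3)$. It is also invariant under the permutations of the last $p-2$ factors, and hence under $\fS_p$. The second factorization shows that $p\theta\nu=0$. Since $\theta\nu\Phi=0$, Lemma \ref{lem:core}(i) gives
\[
0=\theta\nu\psi+\sum_i\theta\nu\sigma^i\gamma_E\sigma^{-i}\Phi
=\theta\nu\psi+\theta\nu\gamma_E\Phi t
=\theta\nu(1+\gamma_E\Phi t')\psi,
\]
where $1$ denotes the inclusion of $M_E$.

{\em Step 3.} Put $z_0:=M_E$ and $\mu:=\nu(1+\gamma_E\Phi t')$. Then $\mu\psi$ factors through $(V\otimes E\oplus E\otimes V)\otimes z$, and in particular $\varpi\psi=0$. As $H(t')=0$, the map $H(\varpi)$ is the surjection in \eqref{eq:frobenius}. Therefore $\psi$ lifts to a map $M_V\to z_1$ which is an isomorphism on $H$, hence an isomorphism. Both conditions of Definition \ref{def:AR} follow.
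\end{proof}

\subsection{Characteristic zero}\label{sub:zero}
\begin{proposition}\label{prop:zero}
Let $R\neq0$ be a rational commutative ring spectrum whose nonzero homogeneous elements of even degree are invertible. Then $\Mod(R)$ has a fibre functor with the Artin--Rees property.
\end{proposition}
\begin{proof}
By the height zero case of the Nullstellensatz \cite{BSY}, there is a map of commutative ring spectra $R\to L[u^{\pm1}]$, with $L$ a field and $|u|=2$. Let $H$ be the associated fibre functor. Call an $R$-module {\em even} if it is built from finitely many cells of even dimension. If $X$ is even, then $H(X)$ is purely even, and $H$ turns the cell filtration of $X$ into short exact sequences. By induction on the number of cells, we obtain:
\begin{equation}\label{eq:even}
\text{a map }\Sigma^{2i}R\to X\text{ to an even module which vanishes on }H\text{ is zero.}
\end{equation}

We first refine a given cover to one for which $E$ and $V$ are even. Let $k_*$ be the graded field $\pi_{\mathrm{even}}R$. Starting from $K_0:=R$, form $K_{n+1}$ by attaching cells to $K_n$ along a homogeneous $k_*$-basis of $\pi_{\mathrm{odd}}K_n$. Inductively, $\pi_{\mathrm{even}}K_n=k_*$. Indeed, no even class is created because we used a basis, and none is killed because a class which factors through an odd suspension of $R$ vanishes on $H$. So $K:=\colim K_n$ has $\pi_*K=k_*$.

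Choose an even linear form on $H(K)$ which takes the value $1$ on the bottom cell. It induces a natural transformation
\[
\pi_*(K\otimes_RX)\otimes_{k_*}L[u^{\pm1}]\too\pi_*(L[u^{\pm1}]\otimes_RX).
\]
This is invertible for $X=R$, and hence for all $X$. The boundary map $R\to\Sigma V$ of our cover therefore vanishes in $K\otimes_R\Sigma V$. It already vanishes in $Q\otimes_R\Sigma V$ for some finite subcomplex $Q\subset K$ containing the bottom cell. The dual of $R\to Q$ is the required refinement.

Assume now that $E$ and $V$ are even. The fibre $F$ of $\pi\otimes\pi$ sits in a cofibre sequence
\[
V\otimes E\oplus E\otimes V\too F\stackrel{c}{\too}\Sigma(V\otimes V).
\]
By \eqref{eq:even}, the composite of $c$ with $\Sigma^{-1}R\to F$ is zero. So $c$ extends to a map $c'\colon E\otimes E\to\Sigma(V\otimes V)$, and $H(c')=0$ for parity reasons. Take $z:=R$, and let $\mu$ be the fibre of $c'$. Then $H(\mu)$ is surjective. Moreover, $\mu$ induces a map $z_1\to F$ which is killed by $c$. This is what Definition \ref{def:AR} requires.
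\end{proof}

\subsection{Construction of a compact object}\label{sub:object}
\begin{proposition}\label{prop:object}
If $\cT$ has a fibre functor $H$ with the Artin--Rees property, then every invertible $\cT$-module $\cC$ contains a nonzero compact object.
\end{proposition}

We use two results of Krause \cite[Cor.~1.9 and Cor.~2.4]{Krause} about a compactly generated category and its restricted Yoneda functor to modules over the compact objects. First, every coproduct-preserving homological functor to a Grothendieck category extends uniquely to an exact colimit-preserving functor on modules. Second, the injective modules, and the maps between them, are in the image of the restricted Yoneda functor.

Let $\cA$ be the quotient of the category of $\cT^c$-modules by the kernel of $H$. The objects $y(x)$ generate $\cT$ under colimits, so we may fix $y_0\in\cD$ and $x_0\in\cC$ with $H(y_0(x_0))\neq0$. Let $\cB$ be the quotient of the category of $\cI^c$-modules by the kernel of $Hy_0\circ\colim$. The class in $\cB$ of an object of $\cI$ depends only on its colimit. We thus have homological functors $\cT\to\cA$ and $\cC\to\cB$, both written $x\mapsto\bar x$, which preserve filtered colimits.

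Day convolution makes $\cA$ symmetric monoidal and $\cB$ a module category over it, compatibly with these functors. Both products are exact in each variable. Indeed, the faithful exact functors $H$ and $Hy_0$ turn them into the tensor product of vector spaces.

By \eqref{eq:swap}, for every $y\in\cD$ we have an isomorphism of functors
\[
Hy(-)\otimes H(y_0(x_0))\simeq H(\ell)\otimes H(y(x_0))\otimes Hy_0(-).
\]
So $y$ induces an exact colimit-preserving functor $\bar y\colon\cB\to\cA$. By passing to colimits, \eqref{eq:swap} extends to all pairs of objects of $\cB$. Choose a compact morphism $y_1\to y_0$ such that $H(y_1(x_0))\to H(y_0(x_0))$ is nonzero, and let $\Omega\colon\cB\to\cA$ be the image of $\bar y_1\to\bar y_0$. Taking images in \eqref{eq:swap}, we get natural isomorphisms
\begin{equation}\label{eq:swap2}
\Omega(M')\otimes M\simeq\bar\ell\otimes\Omega(M)\otimes M',\qquad M,M'\in\cB.
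\end{equation}
The case $M=\bar x_0$ shows that $\Omega$ is exact, faithful, and colimit-preserving.

Call an object of $\cA$, resp. $\cB$, {\em finite} if $H$, resp. $H\Omega$, sends it to a finite dimensional space. By Lemma \ref{lem:proper}, compact morphisms of $\cC$ have finite image in $\cB$. It follows that every object of $\cA$ or $\cB$ is the union of its finite subobjects. So these categories are locally Noetherian, and finite objects are finitely presented. In particular, a finite object $A\in\cA$ is the cokernel of a map $v$ between dualizable objects. Since $\otimes$ is exact, $A$ is itself dualizable, with dual $\ker(v^\vee)$.

Finally, note that for every epimorphism $Y\to\bar\one$ of $\cA$ there is a cover $\pi$ such that $\bar\pi$ lifts to $Y$. To see this, represent the epimorphism by a map of $\cT^c$-modules to the module represented by $\one$. Its source is a quotient of a sum of representables, and on one of these the map is nonzero after applying $H$.

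The next lemma is the main use of invertibility.

\begin{lemma}\label{lem:efface}
Let $N\to W$ be an epimorphism of $\cB$, with $W$ finite. Then there is a cover $\pi$ such that $\bar\pi\otimes W$ lifts to $N$.
\end{lemma}
\begin{proof}
We may assume that $N$ is finite and that $W\neq0$. Put $A:=\Omega(W)$, and write $B'\to B$ for the epimorphism $\bar\ell\otimes\Omega(N)\to\bar\ell\otimes\Omega(W)$. By \eqref{eq:swap2}, the morphism $A\otimes N\to A\otimes W$ is isomorphic to $B'\otimes W\to B\otimes W$.

Pull back $B'\otimes B^\vee\to B\otimes B^\vee$ along the coevaluation. This gives an epimorphism $Y\to\bar\one$ such that $Y\otimes B\to B$ lifts to $B'$. Hence $Y\otimes A\otimes W\to A\otimes W$ lifts to $A\otimes N$. After tensoring with $A^\vee$ and evaluating, we find that $(Y\otimes A^\vee\otimes A)\otimes W\to W$ lifts to $N$. It remains to choose a cover which lifts along the epimorphism $Y\otimes A^\vee\otimes A\to\bar\one$.
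\end{proof}

\begin{lemma}\label{lem:ext}
Let $\alpha\in\Ext^n_\cB(W,M)$, with $W$ finite and $n\geq2$. Then $\bar z\otimes\alpha=0$ for some $z\in\cT^c$ with $H(z)\neq0$.
\end{lemma}
\begin{proof}
A cover defines a class $\delta\in\Ext^1_\cA(\bar\one,\bar V)$. Apply Lemma \ref{lem:efface} to the last map of a Yoneda extension representing $\alpha$. We obtain a cover such that $\alpha=\alpha'\circ(\delta\otimes W)$, with $\alpha'\in\Ext^{n-1}_\cB(\bar V\otimes W,M)$. Repeat the argument with $\alpha'$, and pass to a common refinement. Then $\alpha$ factors through $\delta\otimes\delta\otimes W$. Up to sign, $\delta\otimes\delta\otimes\bar z$ is the class of the exact sequence
\[
0\too\bar V\otimes\bar V\otimes\bar z\too(\bar V\otimes\bar E\oplus\bar E\otimes\bar V)\otimes\bar z\too\bar E\otimes\bar E\otimes\bar z\too\bar z\too0.
\]
For $z$ as in Definition \ref{def:AR}, this resolution of $\bar z$ receives a map from the resolution $\bar z_1\to\bar z_0$, which has length one. Hence $\delta\otimes\delta\otimes\bar z=0$.
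\end{proof}

\begin{lemma}\label{lem:lift}
Let $X\in\cT$, and let $\beta\colon\bar\one\to\bar X$ be a morphism of $\cA$. There is an object $z\in\cT^c$, with $H(z)\neq0$, such that $\beta\otimes\bar z$ comes from a morphism $z\to X\otimes z$ of $\cT$.
\end{lemma}
\begin{proof}
Represent $\beta$ by a roof of $\cT^c$-modules, and map a representable module to its apex as above. This gives a cover $\pi$ and a map $h\colon E\to X$ with $\bar h=\beta\bar\pi$. The map $h\varphi$ vanishes on $H$. So it factors through a map $V\to X'$ of $\cT^c$ which vanishes on $H$. The fibre $\pi'\colon E'\to\one$ of the adjoint map $\one\to V^\vee\otimes X'$ is a cover with $h\varphi\otimes\pi'=0$. Thus $h\otimes\pi'$ vanishes on $V\otimes E'$ and on $E\otimes V'$.

Replace $\pi$ and $\pi'$ by a common refinement, still denoted by $\pi$. We get a map $\chi\colon E\otimes E\to X$ which vanishes on $V\otimes E\oplus E\otimes V$ and satisfies $\bar\chi=\beta(\bar\pi\otimes\bar\pi)$. Take $\mu$ as in Definition \ref{def:AR}. The map $(\chi\otimes z)\mu$ vanishes on $z_1$, so it equals $g\varpi$ for some $g\colon z\to X\otimes z$. Since $\bar\varpi$ is an epimorphism, $\bar g=\beta\otimes\bar z$.
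\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:object}]
We start with the obstruction class of Benson--Krause--Schwede \cite{BeKS}. Choose a nonzero finite object $W_0\in\cB$ and an exact sequence
\[
0\too W_0\too I^0\too I^1\too M\too0,
\]
with $I^0$ and $I^1$ injective. The injective objects of $\cB$ form a full subcategory of the injective $\cI^c$-modules. Hence $I^0\to I^1$ comes from a morphism of $\cI$, and therefore from one of $\cC$. The fibre $x'$ of the latter fits into an extension
\[
0\too\Sigma^{-1}M\too\bar x'\too W_0\too0,
\]
whose class lies in $\Ext^1_\cB(W_0,\Sigma^{-1}M)\simeq\Ext^3_\cB(W_0,\Sigma^{-1}W_0)$. For $z\in\cT^c$, the functor $\bar z\otimes-$ is exact and preserves injectives, so it is compatible with this isomorphism. By Lemma \ref{lem:ext}, the extension splits after tensoring with some $\bar z\neq0$. We have thus found an object $x\in\cC$ such that $\bar x$ has a nonzero finite direct summand $W$.

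Since $W$ is finitely presented, its inclusion lifts to $W\to\bar a$ for some compact morphism $f\colon a\to x$ with $a\in\cC^\kappa$. Let $r$ be the composite $\bar x\to W\to\bar a$. Then $e:=r\bar f$ is a nonzero idempotent endomorphism of $\bar a$. Represent $f$ by a map $\one\to a^\vee(x)$, and compose it with the image of $r$ under the functor $\cB\to\cA$ induced by $a^\vee$. This yields a morphism $\beta\colon\bar\one\to\overline{a^\vee(a)}$. By naturality of the evaluation, $\beta$ induces the endomorphism $e$.

Lemma \ref{lem:lift} provides an object $z$, with $H(z)\neq0$, and a lift $z\to a^\vee(a)\otimes z$ of $\beta\otimes\bar z$. This lift induces a compact endomorphism $j$ of $z\otimes a$ with $\bar j=\bar z\otimes e$. As $\bar j$ is a nonzero idempotent, $1-j$ is not invertible. By Lemma \ref{lem:fredholm}, $\cone(1-j)$ is a nonzero compact object.
\end{proof}

\subsection{Globalization}\label{sub:global}
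\begin{proposition}\label{prop:local}
If $\cP$ satisfies (A1) or (A2), then every invertible $\cT_\cP$-module contains a nonzero compact object.
\end{proposition}
\begin{proof}
In case (A1), the fibre functor descends to $\cT_\cP^c$, where it kills no nonzero object. So Propositions \ref{prop:odd} and \ref{prop:object} apply.

In case (A2), Lemma \ref{lem:descent}(i) reduces us to an invertible module $\cC$ over $\Mod(R)$, with $R\neq0$ rational. We kill even elements as in \cite{Mathew}. If $x\in\pi_*R$ is a non-unit of even degree, then $R\otimes_{\bbQ[x]}\bbQ\simeq\cone(x)$ is a nonzero dualizable commutative $R$-algebra. Well-order the homogeneous elements of even degree, and perform this construction successively for each one whose image is not a unit, taking colimits at the limit stages. Then repeat the whole procedure countably many times.

The result is a continuous transfinite sequence $R=R_0\to R_1\to\cdots\to R_\lambda$ whose last term satisfies the hypothesis of Proposition \ref{prop:zero}. By Proposition \ref{prop:object}, $\cC_{R_\lambda}$ has a nonzero compact object. By Lemma \ref{lem:descent}, the least ordinal with this property is neither a successor nor a nonzero limit. Hence it is $0$.
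\end{proof}

We now finish the proof of Theorem \ref{thm:main1}. The argument adapts the Thomason--Neeman extension of compact objects \cite{Neeman}, which also underlies the gluing in \cite{Toen}; see \cite{Efimov} for dualizable categories.

Let $\cC$ be an invertible $\cT$-module, and let $\cC_0$ be the localizing subcategory generated by its compact objects. It is stable under the action of $\cT$. Let $\Gamma\to\one\to A$ be the cofibre sequence of the finite localization which kills the objects $c^\vee(c)$, for $c\in\cC$ compact. Every compact object $c$ is a module over $c^\vee(c)$, so $A\otimes c=0$. On the other hand, \eqref{eq:swap} gives
\begin{equation}\label{eq:generate}
\ell\otimes c^\vee(c)\otimes x\simeq c^\vee(x)\otimes c,\qquad x\in\cC.
\end{equation}
Hence $\Gamma\otimes x\in\cC_0$ for every $x$.

{\em Step 1: the category $\cC_A$ has no nonzero compact object.} Let $c'\in\cC_A$ be compact. There is a compact morphism $f\colon a\to c'$ of $\cC$ such that $A\otimes f$ has a section $s$. Factor $f$ into compact morphisms $a\to b\to c'$. The composite $b\to c'\to A\otimes a\to\Sigma\Gamma\otimes a$ has its target in $\cC_0$, so it factors through a compact object $w$ of $\cC$.

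Let $a'$ and $b'$ be the fibres of $a\to w$ and $b\to w$. Then $b'\to A\otimes a$ lifts to $a$. The composite $j\colon a'\to b'\to a$ is compact, because $q(a'\to b')\simeq q(a\to b)=0$. The projection $\iota\colon a'\to a$ has cone $w$. By Lemma \ref{lem:fredholm}, $\cone(\iota-j)$ is compact, and hence killed by $A$. Since $A\otimes w=0$, we obtain
\[
0=A\otimes\cone(\iota-j)\simeq\cone\bigl(1-s\circ(A\otimes f)\bigr)\simeq c'\oplus\Sigma c'.
\]

{\em Step 2: we have $A=0$.} Suppose not, and put $\cT':=\Mod_A(\cT)$ and $\cC':=\cC_A$. Choose a minimal prime $\cP$ of $(\cT')^c$; see \cite[Prop.~2.11]{Balmer}. The category $\cT'_\cP$ is the localization of $\cT$ at one of its primes. By Proposition \ref{prop:local}, the base change $\cC'_\cP$ has a nonzero compact object.

The localization at $\cP$ is the filtered colimit of the finite localizations $A_s$ which kill a single object $s\in\cP$. By Lemma \ref{lem:descent}(ii), some $\cC'_{A_s}$ has a compact object $c$ with nonzero image in $\cC'_\cP$. There is a compact object $w\notin\cP$ with $w\otimes s=0$. Otherwise, by rigidity, the objects $w\otimes s^{\otimes n}$ with $w\notin\cP$ would form a multiplicative family not containing $0$, and \cite[Lem.~2.2]{Balmer} would give a prime strictly smaller than $\cP$.

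The functor $w^\vee\otimes-$ sends $\cC'$ into its full subcategory $\cC'_{A_s}$. Therefore $w\otimes c$ is compact in $\cC'$. Its image in $\cC'_\cP$ has endomorphism algebra $w\otimes w^\vee\otimes c^\vee(c)$, which is nonzero because the zero ideal of $(\cT'_\cP)^c$ is prime. This contradicts Step 1.

{\em Step 3.} Since $A=0$, the unit lies in the thick $\otimes$-ideal generated by finitely many objects $c_i^\vee(c_i)$. By \eqref{eq:generate}, the compact object $c:=\bigoplus c_i$ generates $\cC$ under colimits and the action of $\cT$. Hence $\cC$ is the category of right modules over $c^\vee(c)$; see \cite[Prop.~4.8.5.8]{HA}. This algebra is Azumaya because $\cC$ is invertible, and Theorem \ref{thm:main1} is proved.

\section{Proof of Theorem \ref{thm:main2}}
By adjunction, we may assume that $f$ and $g$ have source $\one$. Their fibres are then covers. Passing to a common refinement $\pi$, we reduce to the case where $f=g$ is the boundary map $\delta\colon\one\to\Sigma V$.

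The fibre $Y$ of $\delta\otimes\delta$ is the pushout of $E\otimes\one\leftarrow E\otimes E\to\one\otimes E$. The canonical map $E\otimes E\to Y$ lifts $\pi\otimes\pi$, and it vanishes on $V\otimes E$ and on $E\otimes V$. By Proposition \ref{prop:odd}, we may choose $\mu$ as in Definition \ref{def:AR}. The composite $z_0\to E\otimes E\otimes z\to Y\otimes z$ vanishes on $z_1$, so it equals $s\varpi$ for some $s\colon z\to Y\otimes z$. Since $H(\varpi)$ is surjective, the composite $z\to Y\otimes z\to z$ induces the identity on $H$, and is therefore invertible. So $Y\otimes z\to z$ is a split epimorphism, which means that $\delta\otimes\delta\otimes z=0$.

\section{Proof of Theorem \ref{thm:rings}}
For every prime $\cP$, the category $\Mod(R)_\cP$ is the category of modules over a nonzero commutative $R$-algebra $R_\cP$. If $\cP$ has characteristic zero, then $R_\cP$ is rational and (A2) holds. The other primes have odd characteristic, and satisfy (A1) when $R$ has enough fibre functors. So the first assertion follows from Theorem \ref{thm:main1}.

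\subsection*{Items (i) and (ii)}
We use the following result from \cite{BCHS}: a jointly conservative family of colimit-preserving symmetric monoidal functors between rigidly-compactly generated categories is jointly surjective on Balmer spectra. This gives (ii) at once. For (i), the functor from $\Mod(R)$ to the derived category of quasi-coherent sheaves on $X$ is fully faithful, because $\cO_X$ is compact. By Thomason's classification (see \cite{Thomason}), every prime of the category of perfect complexes on $X$ is the kernel of the fibre at a point of $X$.

\subsection*{Item (iii)}
By the thick subcategory theorem \cite{HS}, the primes of characteristic $p$ are the kernels of the Morava $K$-theories $K(n)$, $1\leq n\leq\infty$. For $p>2$ these are homotopy commutative, and setting $v_n=1$ (for $n<\infty$) turns them into fibre functors.

\subsection*{Item (iv)}
Let $\cP$ have characteristic $p$. Let $h\geq1$ be the largest integer such that $F\otimes R_\cP\neq0$ for a finite $p$-local spectrum $F$ of type $h$. Let $z$ be a nonzero compact $R_\cP$-module. Then $F\otimes z\neq0$, because the zero ideal is prime. A $v_h$-self map of $F$ is invertible on $F\otimes z$, because its cone has type $h+1$. Hence the $T(h)$-localization of $z$ is nonzero.

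By \cite[\S\S4--5]{BSY}, the maps from a $T(h)$-local commutative ring spectrum to the Lubin--Tate theories of algebraically closed fields jointly detect nilpotence. So there is such a map $R_\cP\to E$ with $E\otimes_{R_\cP}z\neq0$. Since $p$ is odd, the quotient of $E$ by its maximal ideal is a homotopy commutative $E$-algebra \cite[Thm.~2.6]{Strickland}. It kills no nonzero compact $E$-module. We thus obtain a fibre functor $H_z$ on $\Mod(R_\cP)$ with $H_z(z)\neq0$.

For $w\neq0$ compact, let $S_w$ be the set of nonzero objects $z$ of the thick $\otimes$-ideal generated by $w$. We have $H_z(w)\neq0$ for all $z\in S_w$. The sets $S_w$ have the finite intersection property, so they belong to a common ultrafilter. If $w$ is a retract of a module with $N$ cells, then $\dim H_z(w)\leq N$ for all $z$. The ultraproduct of the $H_z$ is therefore a fibre functor, and it kills no nonzero compact $R_\cP$-module. Its restriction to $\Mod(R)^c$ has kernel $\cP$.

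\section{Proof of Theorem \ref{thm:equivariant}}
Put $\cT:=\Mod_R(\mathrm{Sp}^G)$. The functors $\Phi^K\colon\cT\to\Mod(\Phi^KR)$ are jointly conservative. By \cite{BCHS}, every prime of $\cT^c$ is pulled back along one of them. So the primes of positive characteristic satisfy (A1).

Let $\cP$ have characteristic zero. The rationalization of $\cT$ is a product, indexed by the conjugacy classes of subgroups $K$, of the categories of $\Phi^KR$-modules in rational spectra with an action of the Weyl group $W_K$; see \cite{Wimmer}. Thus $\cT_\cP$ is a finite localization of one of the factors. In that factor, the commutative algebra of functions on $W_K$ is dualizable, and its category of modules is $\Mod(\bbQ\otimes\Phi^KR)$. Its image in $\cT_\cP$ is nonzero, because its dimension $|W_K|$ is invertible. The modules over this image form a finite localization of $\Mod(\bbQ\otimes\Phi^KR)$, which is again the category of modules over a rational commutative ring spectrum. Hence $\cP$ satisfies (A2), and Theorem \ref{thm:main1} applies.

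\begin{thebibliography}{99}
\bibitem{AG} B.~Antieau and D.~Gepner, {\em Brauer groups and \'etale cohomology in derived algebraic geometry}. Geom. Topol. {\bf 18} (2014).
\bibitem{Balmer} P.~Balmer, {\em The spectrum of prime ideals in tensor triangulated categories}. J. Reine Angew. Math. {\bf 588} (2005).
\bibitem{BalmerNil} P.~Balmer, {\em Nilpotence theorems via homological residue fields}. arXiv:1710.04799.
\bibitem{BKS} P.~Balmer, H.~Krause, and G.~Stevenson, {\em Tensor-triangular fields: ruminations}. arXiv:1707.02167.
\bibitem{BCHS} T.~Barthel, N.~Castellana, D.~Heard, and B.~Sanders, {\em On surjectivity in tensor triangular geometry}. Math. Z. {\bf 308} (2024).
\bibitem{BeKS} D.~Benson, H.~Krause, and S.~Schwede, {\em Realizability of modules over Tate cohomology}. Trans. Amer. Math. Soc. {\bf 356} (2004).
\bibitem{BR} A.~Berele and A.~Regev, {\em Hook Young diagrams with applications to combinatorics and to representations of Lie superalgebras}. Adv. Math. {\bf 64} (1987).
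\bibitem{BSY} R.~Burklund, T.~Schlank, and A.~Yuan, {\em The chromatic Nullstellensatz}. arXiv:2207.09929.
\bibitem{CS} D.~Clausen and P.~Scholze, {\em Condensed mathematics and complex geometry}. Lecture notes, 2022.
\bibitem{Efimov} A.~Efimov, {\em K-theory and localizing invariants of large categories}. arXiv:2405.12169.
\bibitem{HS} M.~Hopkins and J.~Smith, {\em Nilpotence and stable homotopy theory II}. Ann. of Math. {\bf 148} (1998).
\bibitem{JK} G.~James and A.~Kerber, {\em The representation theory of the symmetric group}. Addison-Wesley, 1981.
\bibitem{Krause} H.~Krause, {\em Smashing subcategories and the telescope conjecture -- an algebraic approach}. Invent. Math. {\bf 139} (2000).
\bibitem{HA} J.~Lurie, {\em Higher algebra}. 2017.
\bibitem{Mathew} A.~Mathew, {\em Residue fields for a class of rational $E_\infty$-rings and applications}. J. Pure Appl. Algebra {\bf 221} (2017).
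\bibitem{Neeman} A.~Neeman, {\em The connection between the $K$-theory localization theorem of Thomason, Trobaugh and Yao and the smashing subcategories of Bousfield and Ravenel}. Ann. Sci. \'Ecole Norm. Sup. {\bf 25} (1992).
\bibitem{Ostrik} V.~Ostrik, {\em On symmetric fusion categories in positive characteristic}. Selecta Math. {\bf 26} (2020).
\bibitem{PS} C.~Peskine and L.~Szpiro, {\em Dimension projective finie et cohomologie locale}. Publ. Math. IH\'ES {\bf 42} (1973).
\bibitem{Puig} L.~Puig, {\em The Nakayama conjecture and the Brauer pairs}. S\'eminaire sur les groupes finis III, Publ. Math. Univ. Paris VII {\bf 25} (1986).
\bibitem{Ramzi} M.~Ramzi, {\em Dualizable presentable $\infty$-categories}. arXiv:2410.21537.
\bibitem{Ravenel} D.~Ravenel, {\em Nilpotence and periodicity in stable homotopy theory}. Ann. of Math. Studies {\bf 128}, 1992.
\bibitem{Stefanich} G.~Stefanich, {\em Classification of fully dualizable linear categories}. arXiv:2307.16337.
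\bibitem{Strickland} N.~Strickland, {\em Products on $MU$-modules}. Trans. Amer. Math. Soc. {\bf 351} (1999).
\bibitem{Thomason} R.~Thomason, {\em The classification of triangulated subcategories}. Compositio Math. {\bf 105} (1997).
\bibitem{Toen} B.~To\"en, {\em Derived Azumaya algebras and generators for twisted derived categories}. Invent. Math. {\bf 189} (2012).
\bibitem{Wimmer} C.~Wimmer, {\em A model for genuine equivariant commutative ring spectra away from the group order}. arXiv:1905.12420.
\end{thebibliography}

\end{document}
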